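\documentclass{amsart}

\usepackage[a4paper,hmargin=3.5cm,vmargin=4cm]{geometry}
\usepackage{amsfonts,amssymb}
\usepackage{mathpazo}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newcommand{\hh}{\mathbb{H}}
\newcommand{\erre}{\mathbb{R}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\hv}{\mathbf{h}}

\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title[Isoperimetry and First Eigenvalues in Hyperbolic Space]
{Sharp isoperimetric and Faber--Krahn inequalities \\ for minimal submanifolds of hyperbolic space \\ in codimension at most four}
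\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 53C42, 49Q05; Secondary 58J50, 58J65}

\keywords{Minimal submanifolds, hyperbolic space, isoperimetric inequality, first Dirichlet eigenvalue, $L^1$-moment spectrum, free boundary, Alexandrov--Bakelman--Pucci method}

\begin{abstract}
We prove that a compact $m$-dimensional minimal submanifold of hyperbolic space, of codimension at most four, has at least the boundary area of the geodesic ball of equal volume in $\hh^m$. Only totally geodesic balls give equality. Nothing is assumed about topology or stability, and the inequality extends to all submanifolds with a mean curvature term. In particular every compact minimal surface in $\hh^3$ satisfies $L^2\geq 4\pi A+A^2$. As applications we obtain, in the same codimensions, sharp bounds for the first Dirichlet eigenvalue and for the whole exit time moment spectrum of an arbitrary domain in a minimal submanifold, a volume dependent form of the Cheung--Leung estimate, and the sharp lower volume bound for free boundary minimal submanifolds of a hyperbolic ball.
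\end{abstract}

\maketitle

\section{Introduction}\label{secIntro}

Let $P^m$, $m\geq 2$, be an immersed submanifold of the hyperbolic space $\hh^n$ of curvature $-1$, and let $D\subset P$ be a smooth precompact domain. We write $\lambda_1(D)$ for the lowest eigenvalue of the problem
\begin{equation}
\Delta^P \varphi+\lambda \varphi=0\ \text{ in } D,\qquad \varphi\vert_{\partial D}=0 .
\end{equation}
The moments of the time at which Brownian motion leaves $D$ are governed by the functions $u_0=1$ and
\begin{equation}\label{eqMoments}
\Delta^P u_k+k\,u_{k-1}=0\ \text{ in } D,\qquad u_k\vert_{\partial D}=0,\qquad k\geq 1 .
\end{equation}
Their integrals $\mathcal A_k(D)=\int_D u_k\,dV$ form the \emph{exit time moment spectrum} of $D$. The first of them, $\mathcal A_1(D)$, is the torsional rigidity.

When $P$ is minimal it is natural to compare these invariants with those of a totally geodesic $\hh^m$. Cheung and Leung \cite{CheLe} showed that McKean's bound \cite{McK} survives, namely $\lambda_1(D)\geq (m-1)^2/4$. For extrinsic balls, sharp comparisons with the model ball of the same \emph{radius} are due to Cheng, Li and Yau \cite{CLY} and to Markvorsen \cite{Ma}. Hurtado, Markvorsen and Palmer \cite{HMP}, whose work is the starting point of this paper, treat first eigenvalues and moment spectra of extrinsic balls under general bounds on the ambient curvature and on the mean curvature.

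For a domain of arbitrary shape the natural comparison object is the model ball of the same \emph{volume}. By the work of McDonald \cite{Mc}, see also Gimeno and Palmer \cite{GP}, such a comparison is available once $P$ is known to satisfy the isoperimetric inequality of the model. One is thus led to a classical question: does a minimal submanifold of $\hh^n$ obey the sharp isoperimetric inequality of $\hh^m$?

The Euclidean version of the question goes back to Carleman \cite{Car}. It was answered for surfaces with weakly connected boundary by Li, Schoen and Yau \cite{LSY}, for area minimizers by Almgren \cite{Al}, and for all minimal submanifolds of codimension at most two by Brendle \cite{Br2}. Brendle's method extends to ambient spaces of nonnegative curvature \cite{Br3}.

In hyperbolic space, Choe and Gulliver \cite{CG1} proved $L^2\geq 4\pi A+A^2$ for minimal surfaces with radially connected boundary, which covers one or two boundary curves. In general dimension one has the linear inequality $\Vol(\partial D)\geq(m-1)\Vol(D)$, see \cite{Ya,CG2}, the non-sharp inequality of Hoffman and Spruck \cite{HS}, and sharp inequalities for modified notions of volume \cite{CG2,MS}. We refer to \cite{Ch} for a survey.

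The generalized Cartan--Hadamard conjecture has recently been settled in \cite{OA1,ADNR}, see also \cite{CGW}. Sharp filling inequalities with the Euclidean constant are obtained in \cite{OA2}, and logarithmic Sobolev inequalities for submanifolds in \cite{CM}. These results do not answer the question, since a minimal submanifold need not be area minimizing, simply connected, or negatively curved. To our knowledge it has remained open even for minimal surfaces in $\hh^3$.

\subsection{A first look at the results}

We answer the question in every dimension $m$, provided that the codimension is at most four. Let $B_R$ denote the geodesic $R$-ball in $\hh^m$ and $S_R$ its boundary. The \emph{volume radius} of a compact $m$-manifold $\Sigma$ is the number $R$ with $\Vol(B_R)=\Vol(\Sigma)$. By a \emph{totally geodesic ball} we mean an embedded geodesic ball of some totally geodesic $\hh^m\subset\hh^n$. As in \cite{HMP}, the mean curvature vector $H_\Sigma$ is the trace of the second fundamental form divided by $m$.

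\begin{theoremA}\label{thmA}
Let $\Sigma^m$ be a compact immersed submanifold of $\hh^n$, $n\leq m+4$, with volume radius $R$. Then
\begin{equation}\label{eqMain}
\Vol(\partial\Sigma)+m\int_\Sigma\Vert H_\Sigma\Vert\,dV\ \geq\ \Vol(S_R),
\end{equation}
with equality if and only if $\Sigma$ is a totally geodesic ball.
\end{theoremA}

For a minimal surface of area $A$ and boundary length $L$ this reads $L^2\geq4\pi A+A^2$, whatever the genus and the number of boundary curves. The spectral consequence is as follows.

\begin{theoremA}\label{thmB}
Let $D$ be a smooth precompact domain with volume radius $R$ in a minimal submanifold $P^m$ of $\hh^n$, $n\leq m+4$. Then
\[
\lambda_1(D)\geq\lambda_1(B_R)\qquad\text{and}\qquad \mathcal A_k(D)\leq\mathcal A_k(B_R)\quad\text{for all } k\geq1 .
\]
Equality in any one of these inequalities holds if and only if $D$ is a totally geodesic ball.
\end{theoremA}

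There is a corresponding comparison for submanifolds of bounded mean curvature, see Theorem \ref{thmSpectral}. In that setting we also obtain an explicit bound. Its last member has the form found in \cite[Theorem B]{HMP} for extrinsic balls, but the domain is now arbitrary and $R$ is its volume radius. The Cheung--Leung estimate is the limit $R\to\infty$.

\begin{theoremA}\label{thmC}
Let $P^m$ be a submanifold of $\hh^n$, $n\leq m+4$, with $m\Vert H_P\Vert\leq\alpha\leq m-1$. Every smooth precompact domain $D\subset P$ with volume radius $R$ satisfies
\[
\lambda_1(D)\ \geq\ \frac14\left(\frac{\Vol(S_R)}{\Vol(B_R)}-\alpha\right)^2\ >\ \frac14\big((m-1)\coth R-\alpha\big)^2 .
\]
\end{theoremA}

The method also gives a sharp weighted inequality, Theorem \ref{thmWeighted}, and with it the hyperbolic counterpart of Brendle's volume bound \cite{Br1} in the Euclidean ball. For $m=2$ this bound is due to Freidin and McGrath \cite{FM}.

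\begin{theoremA}\label{thmD}
Let $\Sigma^m$ be a compact minimal submanifold of a geodesic $\rho$-ball in $\hh^n$, $n\leq m+4$. Suppose that $\partial\Sigma$ lies in the boundary sphere and that $\Sigma$ meets this sphere orthogonally along $\partial \Sigma$. Then $\Vol(\Sigma)\geq\Vol(B_\rho)$, with equality only for a totally geodesic ball through the center.
\end{theoremA}

The proofs rest on the Alexandrov--Bakelman--Pucci method, as developed by Cabr\'e \cite{Ca} and carried over to the normal bundle by Brendle \cite{Br2}. Two ingredients are added to it.

The first is to work in the upper half-space, with \emph{Euclidean} supporting hyperplanes. We solve a semilinear Neumann problem for which the Jacobian of the contact map is bounded by the $m$-th power of a ratio of heights. The contact map then compares hyperbolic volumes exactly. This is related in spirit to the treatment of homogeneous weights by Cabr\'e, Ros-Oton and Serra \cite{CRS}, although our weights have negative degree and differ for volume and area.

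The second is what allows codimensions three and four. We keep the change of variables as an \emph{identity}, and show that its defect is a convex function of the squared radius of the target ball. The identity can therefore be differentiated twice, and each derivative removes two normal dimensions. The exchange of two dimensions for one derivative is Archimedes' principle. It underlies codimension two in \cite{Br2} and is used in another context in \cite{BC}.

We do not obtain the inequality in codimension five or higher, see Remark \ref{remCodim}.

\subsection{Outline of the paper}
Section \ref{secPre} fixes the notation and describes the model balls in half-space coordinates. Section \ref{secKey} contains the main estimate. Theorems \ref{thmA} and \ref{thmD} are deduced from it in Section \ref{secIsop}, and Theorems \ref{thmB} and \ref{thmC} in Section \ref{secSpec}.

\section{Preliminaries and Comparison Setting}\label{secPre}

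Throughout, $\Sigma$ is a smooth compact manifold of dimension $m\geq2$, with smooth and possibly empty boundary, smoothly immersed in $\hh^n$. A totally geodesic inclusion $\hh^n\subset\hh^{m+4}$ changes neither the induced metric nor the mean curvature. We therefore assume from now on that $n=m+4$.

\subsection{The half-space model}\label{subsecHalf}

Fix a unit vector $e\in\erre^n$. We realize $\hh^n$ as the half-space where the height $y=\langle e,\cdot\,\rangle$ is positive, with metric $y^{-2}\langle\cdot,\cdot\rangle$. Let $X:\Sigma\to\erre^n$ be the immersion.

In Sections \ref{secPre}--\ref{secIsop} the symbols $g$, $\nabla$, $\Div$, $\Delta$, $dx$, the second fundamental form $\II$, the normal spaces $N_x$ and the outward unit conormal $\nu$ all refer to the \emph{Euclidean} geometry of $X$. The symbols $\Vol$, $dV$, $dA$ and $H_\Sigma$ refer to the \emph{hyperbolic} geometry. Thus $dV=y^{-m}dx$, and $dA$ is $y^{1-m}$ times the Euclidean measure on $\partial\Sigma$.

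By the usual formula for a conformal change, the hyperbolic second fundamental form is $\II+y^{-1}g\,e^\perp$, where $e^\perp$ is the normal part of $e$. Hence the normal field
\begin{equation}\label{eqH}
\hv=y\tr\II+m\,e^\perp
\end{equation}
has Euclidean length $|\hv|=m\Vert H_\Sigma\Vert$. Since $\nabla y$ is the tangential part of $e$, every $u\in C^2(\Sigma)$ satisfies
\begin{align}
y^{m}\Div(y^{1-m}\nabla u)&=y\Delta u-(m-1)\langle e,\nabla u\rangle,\label{eqDiv1}\\
y^{m+1}\Div(y^{-m}\nabla u)&=y\Delta u-m\langle e,\nabla u\rangle.\label{eqDiv2}
\end{align}

\subsection{The model balls}\label{subsecModel}

The isoperimetric profile $I$ of $\hh^m$ is defined by $I(\Vol(B_R))=\Vol(S_R)$. Its derivative at $\Vol(B_R)$ is $(m-1)\coth R$. So $I$ is strictly concave, with $I(0)=0$. It follows that $I$ is strictly subadditive, that $I(v)/v$ is decreasing, and that
\begin{equation}\label{eqProfile}
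I(v)/v>I'(v)>m-1\qquad\text{for all } v>0 .
\end{equation}

For $c\in\erre$ we introduce the affine function
\[
\ell_c(\xi)=c+\langle e,\xi\rangle,\qquad \xi\in\erre^n .
\]
Let $\mathbb B^m$ be the open unit ball of an $m$-dimensional linear subspace of $\erre^n$ containing $e$. For $c\geq1$ put
\[
K_j(c)=\int_{\mathbb B^m}\ell_c(\zeta)^{\,j-m}\,d\zeta\ \in\ (0,\infty],\qquad j=0,1 .
\]

\begin{lemma}\label{lemModel}
We have $K_0(\coth R)=\Vol(B_R)$ and $K_0(1)=\infty$. Moreover, for all $v>0$ and $c\geq1$,
\begin{equation}\label{eqTangent}
(m-1)\,c\,v+K_1(c)\ \geq\ I(v),
\end{equation}
and the inequality is strict when $c=1$.
\end{lemma}

\begin{proof}
Let $c=\coth R$. The Euclidean ball $ce+\mathbb B^m$ lies in a vertical $\hh^m$ and extends from height $c-1$ to height $c+1=(c-1)\exp(2R)$. It is therefore a geodesic $R$-ball, and the point $ce+\zeta$ has height $\ell_c(\zeta)$. This gives $K_0(c)=\Vol(B_R)$. Monotone convergence gives $K_0(1)=\infty$.

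On $\mathbb B^m$ we have $\Div(\ell_c^{1-m}\zeta)=\ell_c^{1-m}+(m-1)c\,\ell_c^{-m}$. Hence
\[
\Vol(S_R)=K_1(c)+(m-1)\,c\Vol(B_R).
\]
Now fix $v=\Vol(B_R)$ and let $c>1$ vary. The left side of \eqref{eqTangent} equals $I(v)$ at $c=\coth R$. Its derivative $(m-1)(v-K_0(c))$ is negative for $c<\coth R$ and positive for $c>\coth R$. This proves \eqref{eqTangent} for $c>1$, and monotone convergence gives the strict inequality at $c=1$.
\end{proof}

\section{Convex sets and the gradient \\ of a Neumann solution}\label{secKey}

This section has two parts. In the first we establish a convexity property of the volume that a ball has outside a convex set. In the second we apply it in each normal space of $\Sigma$.

\subsection{The complement of a convex set}

\begin{lemma}\label{lemThree}
Let $C\subset\erre^3$ be convex, and let $f(t)$ be the Lebesgue measure of $\{\eta\notin C:|\eta|^2<t\}$. Then $f$ is convex on $\erre$. If $f(t_1)>0$, there is $\delta>0$ such that $f(t)-\delta t^2$ is convex on $[t_1-\delta,t_1]$.
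\end{lemma}

\begin{proof}
If $C$ is empty, then $f(t)=\frac{4\pi}{3}t_+^{3/2}$ and both claims are clear. Otherwise we may take $C$ closed, because the boundary of a convex set has measure zero. Let $z$ be the point of $C$ nearest to the origin. For $t\leq|z|^2$ we again have $f(t)=\frac{4\pi}3t_+^{3/2}$.

For $t>|z|^2$ we use polar coordinates centered at $z$. The ray from $z$ in the direction $\omega\in S^2$ leaves $C$ at a distance $\rho_C(\omega)\in[0,\infty]$. It leaves the ball $\{|\eta|^2<t\}$ at the distance $\rho=\rho(\omega,t)>0$ given by
\[
\rho^2+2a\rho=t-|z|^2,\qquad a=\langle z,\omega\rangle .
\]
Therefore
\begin{equation}\label{eqPolar}
f(t)=\frac13\int_{S^2}\big(\rho(\omega,t)^3-\rho_C(\omega)^3\big)_+\,d\omega .
\end{equation}
Here $\rho+a=(a^2+t-|z|^2)^{1/2}$ lies in $(0,\sqrt t\,]$, and $\partial_t\rho=1/(2(\rho+a))$. We get
\begin{equation}\label{eqSecond}
\frac{\partial^2}{\partial t^2}\,\frac{\rho^3}{3}
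=\frac{\partial}{\partial t}\,\frac{\rho^2}{2(\rho+a)}
=\frac{t-|z|^2}{4(\rho+a)^3}\ \geq\ \frac{t-|z|^2}{4\,t^{3/2}}\ >0 .
\end{equation}
So each integrand in \eqref{eqPolar} is convex in $t$, and $f$ is convex for $t>|z|^2$.

It remains to look at $t=|z|^2$. If $z=0$, then $f(t)=O(|t|^{3/2})$. If $z\neq0$, then $C$ lies in the half-space $\{\langle\eta-z,z\rangle\geq0\}$. Its part inside the ball is then contained in a cap of volume $O((t-|z|^2)^2)$. In both cases $f$ is differentiable at $|z|^2$, and hence convex on $\erre$.

The last claim is clear when $t_1\leq|z|^2$. Otherwise choose $t_0\in(|z|^2,t_1)$ with $f(t_0)>0$. The directions with $\rho(\omega,t_0)>\rho_C(\omega)$ form a set of positive measure. For these directions \eqref{eqSecond} bounds the second derivative of the integrand from below by a positive constant on $[t_0,t_1]$.
\end{proof}

For a function $F$ defined to the left of $t_1$ we write
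\[
\underline{F}''(t_1)=\liminf_{\varepsilon\downarrow0}\frac{F(t_1-\varepsilon)-2F(t_1-2\varepsilon)+F(t_1-3\varepsilon)}{\varepsilon^2}.
\]

\begin{lemma}\label{lemFour}
Let $E=\{\eta\in\erre^4:|\eta|<r\}$, and let $a$ be an affine function which is positive on $E$. Let $q:E\to[0,1]$ be a function whose superlevel sets $\{q>s\}$, $0<s<1$, are convex. Then
\[
F(t)=\int_{\{|\eta|^2<t\}}\big(1-q(\eta)\big)\,a(\eta)\,d\eta
\]
is convex on $(-\infty,r^2]$. If $\underline F''(r^2)=0$, then $q=1$ almost everywhere.
\end{lemma}

\begin{proof}
Choose orthonormal coordinates $\eta=(\sigma,\eta')\in\erre\times\erre^3$ in which $a$ depends only on $\sigma$. Let $f_{s,\sigma}$ be the function that Lemma \ref{lemThree} associates with the convex set $\{\eta':(\sigma,\eta')\in E,\ q(\sigma,\eta')>s\}$. Since $1-q=\int_0^1\mathbf 1_{\{q\leq s\}}\,ds$, we have
\[
F(t)=\int_0^1\int_{-r}^{r}a(\sigma)\,f_{s,\sigma}(t-\sigma^2)\,d\sigma\,ds ,\qquad t\leq r^2 .
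\]
Thus $F$ is convex. If $q<1$ on a set of positive measure, then $f_{s,\sigma}(r^2-\sigma^2)>0$ for a set of pairs $(s,\sigma)$ of positive measure. The last part of Lemma \ref{lemThree} and Fatou's lemma then give $\underline F''(r^2)>0$.
\end{proof}

\subsection{The distribution of the gradient}

We can now state the main estimate.

\begin{proposition}\label{propKey}
Let $\Sigma^m\subset\hh^{m+4}$ be compact and connected. Let $c\in\erre$ and $u\in C^2(\Sigma)$, and put $U=\{x\in\Sigma:|\nabla u(x)|<1\}$. Suppose that
\begin{equation}\label{eqPDE}
y\,\Delta u=m\,\ell_c(\nabla u)-|\hv|\ \text{ on } U,\qquad \partial_\nu u=1\ \text{ on }\partial\Sigma .
\end{equation}
Then $c\geq1$, and
\begin{equation}\label{eqKey}
\int_U\ell_c(\nabla u)^{\,j}\,dV\ \geq\ K_j(c),\qquad j=0,1 .
\end{equation}
If equality holds for one value of $j$ and $\Sigma\setminus U$ has measure zero, then $\Sigma$ is a totally geodesic ball.
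\end{proposition}

\begin{proof}
Write $\ell=\ell_c$. Note that $U$ is an open subset of the interior of $\Sigma$.

\smallskip
\emph{Step 1: the contact map.} Put
\[
E_x=\{\eta\in N_x:|\nabla u(x)|^2+|\eta|^2<1\},\qquad \mathcal N=\{(x,\eta):x\in U,\ \eta\in E_x\}.
\]
As in \cite{Br2}, define on $\mathcal N$
\[
\Phi(x,\eta)=\nabla u(x)+\eta,\qquad Q(x,\eta)=\nabla^2u(x)-\langle\II_x,\eta\rangle .
\]
The map $\Phi$ is of class $C^1$ and takes values in the open unit ball of $\erre^n$. In orthonormal tangent and normal frames its differential is block triangular, with diagonal blocks $Q$ and the identity. Its Jacobian with respect to $d\eta\,dx$ is therefore $\det Q$. By \eqref{eqH} and \eqref{eqPDE},
\begin{equation}\label{eqTrace}
\begin{aligned}
y\tr Q&=m\,\ell(\nabla u)-|\hv|-\langle\hv-m\,e^\perp,\eta\rangle\\
&=m\,\ell(\Phi)-|\hv|-\langle\hv,\eta\rangle\ \leq\ m\,\ell(\Phi).
\end{aligned}
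\end{equation}

Let $|\xi|<1$, and let $x$ be a point where $u-\langle\xi,X\rangle$ attains its minimum over $\Sigma$. The conormal derivative of this function is $1-\langle\xi,\nu\rangle>0$, so $x\notin\partial\Sigma$. The first and second order conditions at $x$ say that $\xi=\Phi(x,\eta)$ with $(x,\eta)\in\mathcal N$ and $Q(x,\eta)\geq0$. By \eqref{eqTrace}, $\ell(\xi)\geq0$. As $\xi$ was arbitrary, $c\geq1$. In particular $\ell>0$ on the open unit ball.

\smallskip
\emph{Step 2: an exact change of variables.} Since $X$ need not be injective, we first remove repetitions. From each of the finite sets $X^{-1}(p)$, $p\in X(\Sigma)$, select one point at which $u$ is least. Ties are broken by the lexicographic order of a fixed embedding of $\Sigma$ in some Euclidean space. The selected points form a Borel set $\Sigma_0$. For $x\in U\cap\Sigma_0$ let
\[
C_x=\big\{\eta\in E_x:\ u(x')-u(x)\geq\langle\Phi(x,\eta),X(x')-X(x)\rangle\ \text{ for all }x'\in\Sigma\big\},
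\]
and for $x\in U\setminus\Sigma_0$ let $C_x=\emptyset$. Each $C_x$ is convex, being the intersection of a ball with half-spaces. Moreover $Q(x,\cdot)\geq0$ on $C_x$.

The convex function $\psi(\xi)=\max_\Sigma(\langle\xi,X\rangle-u)$ is differentiable almost everywhere. Where it is differentiable, the maximizers are exactly those points of $X^{-1}(\nabla\psi(\xi))$ at which $u$ is least, and exactly one of them lies in $\Sigma_0$. By Step 1, almost every $\xi$ in the unit ball thus equals $\Phi(x,\eta)$ for \emph{exactly one} pair with $\eta\in C_x$. The area formula gives, for every Borel function $\phi\geq0$,
\begin{equation}\label{eqArea}
\int_{\{|\xi|<1\}}\phi(\xi)\,d\xi=\int_U\int_{C_x}\phi(\Phi)\,\det Q\,d\eta\,dx .
\end{equation}

Define $q_x:E_x\to\erre$ by
\[
q_x(\eta)=\frac{\det(yQ(x,\eta))}{\ell(\Phi(x,\eta))^m}\ \text{ for }\eta\in C_x,\qquad q_x(\eta)=0\ \text{ otherwise.}
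\]
By \eqref{eqTrace} and the arithmetic--geometric mean inequality, $0\leq q_x\leq1$. Both $Q$ and $\ell(\Phi)$ are affine in $\eta$, and $\det^{1/m}$ is concave on nonnegative symmetric matrices. So for $0<s<1$ the set
\[
\{q_x>s\}=\big\{\eta\in C_x:\det(yQ)^{1/m}-s^{1/m}\ell(\Phi)>0\big\}
\]
is convex.

Fix $j\in\{0,1\}$ and $0<t<1$. We use \eqref{eqArea} with $\phi=\ell^{\,j-m}\mathbf 1_{\{|\xi|^2<t\}}$ and recall that $dV=y^{-m}dx$. This gives
\begin{equation}\label{eqExact}
\int_{\{|\xi|^2<t\}}\ell^{\,j-m}\,d\xi
=\int_U\int_{\{|\eta|^2<t-|\nabla u|^2\}}q_x(\eta)\,\ell(\Phi)^j\,d\eta\,dV .
\end{equation}

\smallskip
\emph{Step 3: two derivatives.} A ball of radius $r$ in $\erre^4$ has volume $\pi^2r^4/2$. The function $\ell$ is constant in the four directions orthogonal to $\mathbb B^m$. So the left side of \eqref{eqExact} equals
\[
\frac{\pi^2}{2}\int_{\mathbb B^m}(t-|\zeta|^2)_+^2\,\ell(\zeta)^{\,j-m}\,d\zeta .
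\]
The function $\ell(\Phi)^j$ is affine in $\eta$, so its mean over a ball centered at $\eta=0$ is $\ell(\nabla u)^j$. With $q_x$ replaced by $1$, the right side of \eqref{eqExact} would therefore be
\[
\frac{\pi^2}{2}\int_U(t-|\nabla u|^2)_+^2\,\ell(\nabla u)^j\,dV .
\]
For $0<\tau<1$ put
\[
G(\tau)=\int_{\{|\nabla u|^2<\tau\}}\ell(\nabla u)^j\,dV-\int_{\mathbb B^m\cap\{|\zeta|^2<\tau\}}\ell^{\,j-m}\,d\zeta .
\]
Subtracting the two expressions above, we arrive at
\begin{equation}\label{eqDefect}
\pi^2\int_0^t(t-\tau)\,G(\tau)\,d\tau=\int_UF_x\big(t-|\nabla u(x)|^2\big)\,dV ,
\end{equation}
where $F_x$ is the function of Lemma \ref{lemFour} for $E=E_x$, $q=q_x$ and $a=\ell(\Phi(x,\cdot))^j$.

By that lemma, the right side of \eqref{eqDefect} is convex in $t\in(0,1)$. Hence $G\geq0$ almost everywhere. Letting $\tau\to1$ we obtain \eqref{eqKey}.

\smallskip
\emph{Step 4: equality.} Suppose that equality holds in \eqref{eqKey} and that $U$ has full measure. Then $G(\tau)\to0$ as $\tau\to1$. We take second differences in \eqref{eqDefect} at the points $1-\varepsilon$, $1-2\varepsilon$, $1-3\varepsilon$, and divide by $\varepsilon^2$. The left side tends to zero. By Fatou's lemma, $\underline{F_x}''(1-|\nabla u(x)|^2)=0$ for almost every $x\in U$. Lemma \ref{lemFour} then gives $q_x(\eta)=1$ almost everywhere in $\mathcal N$.

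At such points equality holds in the arithmetic--geometric mean inequality, so $yQ=\ell(\Phi)\,g$. By continuity this identity holds on all of $\mathcal N$. We separate its constant and linear parts in $\eta$ and use that $U$ is dense. This yields
\[
y\,\nabla^2u=\ell(\nabla u)\,g,\qquad \II+y^{-1}g\,e^\perp=0\qquad\text{on }\Sigma .
\]
By the second equation $\Sigma$ is totally geodesic. It is thus isometrically immersed in some $\hh^m$, and in particular $\partial\Sigma\neq\emptyset$.

Since $|\nabla u|\leq1$ on $\Sigma$ and $\partial_\nu u=1$, we have $\nabla u=\nu$ along $\partial\Sigma$. By the first equation, all Euclidean principal curvatures of $\partial\Sigma$ in $\Sigma$ equal $\ell(\nu)/y$. The hyperbolic ones are therefore $\ell(\nu)-\langle e,\nu\rangle=c$.

So $\partial\Sigma$ is strictly convex, and any two points of $\Sigma$ are joined by a hyperbolic geodesic within $\Sigma$. Geodesics of $\hh^m$ are injective, so $X$ is an embedding. Its image is a compact convex domain of $\hh^m$ whose boundary has all principal curvatures equal to the constant $c$. Such a domain is a geodesic ball.
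\end{proof}

\begin{remark}\label{remCodim}
The codimension enters only in Step 3. In codimension six, for instance, one would need the third derivative of the analogue of $F$ to be nonnegative. If $q$ is the characteristic function of a ball of radius $\rho$ about the origin of $\erre^6$ and $a=1$, that analogue is a multiple of $(t^3-\rho^6)_+$, and the property fails. This limits the method. It does not suggest that \eqref{eqMain} is false in higher codimension.
\end{remark}

\section{Isoperimetric comparison theorems}\label{secIsop}

Proposition \ref{propKey} places no condition on $\Delta u$ outside $U$. We shall extend the equation \eqref{eqPDE} to all of $\Sigma$ in two ways, and each of them produces a sharp inequality.

\subsection{The isoperimetric inequality}

The following is Theorem \ref{thmA} of the introduction.

\begin{theorem}\label{thmIsop}
Every compact immersed submanifold $\Sigma^m$ of $\hh^{m+4}$ satisfies
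\[
\Vol(\partial\Sigma)+m\int_\Sigma\Vert H_\Sigma\Vert\,dV\ \geq\ I(\Vol(\Sigma)),
\]
with equality if and only if $\Sigma$ is a totally geodesic ball.
\end{theorem}

\begin{proof}
Since $I$ is strictly subadditive, it suffices to treat connected $\Sigma$. Let $\chi(s)=\max\{-1,\min\{1,s\}\}$. We claim that there are $c\in\erre$ and $u\in C^2(\Sigma)$ with
\begin{equation}\label{eqNeumann}
\begin{aligned}
y^m\Div(y^{1-m}\nabla u)&=m\,c+\chi(\langle e,\nabla u\rangle)-|\hv| &&\text{ on }\Sigma,\\
\partial_\nu u&=1&&\text{ on }\partial\Sigma .
\end{aligned}
\end{equation}
Given $w\in C^1(\Sigma)$, define the number $c(w)$ by
\begin{equation}\label{eqCompat}
\Vol(\partial\Sigma)=\int_\Sigma\big(m\,c(w)+\chi(\langle e,\nabla w\rangle)-|\hv|\big)\,dV .
\end{equation}
This is the compatibility condition for the linear Neumann problem obtained by writing $c(w)$ and $\nabla w$ on the right side of \eqref{eqNeumann}. Let $Tw$ be its solution with mean value zero.

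The right side of the linear problem is bounded in $L^\infty$ independently of $w$, and depends continuously on $w$. By the $W^{2,p}$ estimates with $p>m$, the map $T:C^1(\Sigma)\to C^1(\Sigma)$ is continuous and has precompact image. Schauder's theorem provides a fixed point $u$, which lies in $C^{1,\gamma}(\Sigma)$ for some $\gamma\in(0,1)$. As $\chi$ and $|\hv|$ are Lipschitz, the right side of \eqref{eqNeumann} is in $C^{0,\gamma}$. Hence $u\in C^{2,\gamma}(\Sigma)$, and the claim holds with $c=c(u)$.

On $U=\{|\nabla u|<1\}$ we have $\chi(\langle e,\nabla u\rangle)=\langle e,\nabla u\rangle$. By \eqref{eqDiv1}, the function $u$ therefore satisfies \eqref{eqPDE}. Proposition \ref{propKey} gives $c\geq1$, so that $c+\chi\geq0$ everywhere. We now use \eqref{eqCompat}, then \eqref{eqKey} with $j=1$, and finally Lemma \ref{lemModel}:
\begin{align*}
\Vol(\partial\Sigma)+\int_\Sigma|\hv|\,dV
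&=(m-1)\,c\Vol(\Sigma)+\int_\Sigma\big(c+\chi(\langle e,\nabla u\rangle)\big)\,dV\\
&\geq(m-1)\,c\Vol(\Sigma)+\int_U\ell_c(\nabla u)\,dV\\
&\geq(m-1)\,c\Vol(\Sigma)+K_1(c)\\
&\geq I(\Vol(\Sigma)).
\end{align*}

Suppose that equality holds throughout. The last step forces $c>1$. Then $c+\chi>0$, and the first inequality shows that $\Sigma\setminus U$ has measure zero. Equality also holds in \eqref{eqKey}, so $\Sigma$ is a totally geodesic ball. The converse is the definition of $I$.
\end{proof}

\begin{remark}
By scaling, the theorem holds in $\hh^n(b)$ for every $b<0$, with the profile of $\hh^m(b)$. In the limit $b\to0$ one recovers the Euclidean isoperimetric inequality of \cite{Br2}, here for $n\leq m+4$.
\end{remark}

\subsection{A weighted inequality and free boundary submanifolds}

\begin{theorem}\label{thmWeighted}
Let $\Sigma^m$ be a compact immersed submanifold of $\hh^{m+4}$ with volume radius $R$. Let $r$ be the distance from any point $p\in\hh^{m+4}$. Then
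\begin{equation}\label{eqWeighted}
\int_{\partial\Sigma}\cosh r\,dA+m\int_\Sigma\Vert H_\Sigma\Vert\cosh r\,dV\ \geq\ m\coth R\int_\Sigma\cosh r\,dV .
\end{equation}
If equality holds, then $\Sigma$ is a totally geodesic ball.
\end{theorem}

\begin{proof}
A proper component of $\Sigma$ has a strictly smaller volume radius, so we may again assume that $\Sigma$ is connected. We first prove the statement with the weight $y^{-1}$ in place of $\cosh r$. Define $c$ by
\[
\int_{\partial\Sigma}y^{-1}dA+\int_\Sigma|\hv|\,y^{-1}dV=m\,c\int_\Sigma y^{-1}dV .
\]
This is the compatibility condition for the linear problem
\[
y^{m+1}\Div(y^{-m}\nabla u)=m\,c-|\hv|\ \text{ on }\Sigma,\qquad\partial_\nu u=1\ \text{ on }\partial\Sigma ,
\]
which consequently has a solution $u\in C^2(\Sigma)$. By \eqref{eqDiv2}, $u$ satisfies \eqref{eqPDE}. Proposition \ref{propKey} with $j=0$ gives $c\geq1$ and
\[
K_0(\coth R)=\Vol(\Sigma)\geq\Vol(U)\geq K_0(c).
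\]
Since $K_0$ is strictly decreasing, $c\geq\coth R$, as required. If $c=\coth R$, the equality case of Proposition \ref{propKey} applies.

Now choose the half-space coordinates so that $p=e$. Then
\[
\cosh r=\frac{1+|X|^2}{2y}=\frac12\left(\frac1y+\frac1{\tilde y}\right),\qquad \tilde y=\frac{y}{|X|^2}.
\]
The function $\tilde y$ is the height after inversion in the unit sphere, which is a hyperbolic isometry. Averaging the inequalities for $y^{-1}$ and $\tilde y^{-1}$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmD}]
Let $r$ be the distance from the center of the ball, and let $R$ be the volume radius of $\Sigma$. On a minimal submanifold, the hyperbolic Laplacian of $\cosh r$ is $m\cosh r$. The divergence theorem and the orthogonality along $\partial\Sigma$ give
\[
m\int_\Sigma\cosh r\,dV=\sinh\rho\,\Vol(\partial\Sigma).
\]
In particular $\Vol(\partial\Sigma)>0$. Inequality \eqref{eqWeighted} becomes $\cosh\rho\geq\coth R\,\sinh\rho$, that is, $R\geq\rho$. If $R=\rho$, then $\Sigma$ is a totally geodesic ball of radius $\rho$. Being contained in the ambient $\rho$-ball, it has the same center.
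\end{proof}

\section{Eigenvalue and moment spectrum comparison theorems}\label{secSpec}

In this section all quantities refer to the hyperbolic metric. We fix an immersed submanifold $P^m$ of $\hh^{m+4}$ with $m\Vert H_P\Vert\leq\alpha\leq m-1$, and a smooth, connected, precompact domain $D\subset P$ of volume $V$.

\subsection{The comparison space}

Put $J(v)=I(v)-\alpha v$, which is positive for $v>0$ by \eqref{eqProfile}. Theorem \ref{thmIsop} shows that every smooth compact region $\Omega\subset P$ satisfies
\begin{equation}\label{eqIsopJ}
\Vol(\partial\Omega)\geq J(\Vol(\Omega)).
\end{equation}
In particular $\partial D\neq\emptyset$.

\begin{definition}
The \emph{comparison space} $M^m_W$ is the warped product $[0,\infty)\times_WS^{m-1}_1$ whose warping function is determined by
\[
r(v)=\int_0^v\frac{ds}{J(s)},\qquad \Vol(S_1^{m-1})\,W(r(v))^{m-1}=J(v).
\]
We denote by $D^*$ the ball of volume $V$ about its center.
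\end{definition}

The centered ball of volume $v$ has radius $r(v)$ and boundary area $J(v)$. For $\alpha=0$ we get $W=\sinh$ and $M^m_W=\hh^m$. For $\alpha>0$ the metric is smooth away from the center, and it is continuous at the center because $W(r)/r\to1$.

Regard radial functions on $D^*$ as functions of the enclosed volume $v\in[0,V]$. The Green operator of $D^*$, compare \cite[Section 3]{HMP}, then takes the form
\[
(\mathcal Gf)(v)=\int_v^V\frac1{J(s)^2}\int_0^sf(\sigma)\,d\sigma\,ds .
\]
Its kernel $\int_{\max\{v,\sigma\}}^VJ^{-2}$ is positive and symmetric. The solutions of \eqref{eqMoments} on $D^*$ are $\tilde u_0=1$ and $\tilde u_k=k\,\mathcal G\tilde u_{k-1}$. The positive first eigenfunction $\tilde\varphi$ of $D^*$ is radial and satisfies $\tilde\varphi=\lambda_1(D^*)\,\mathcal G\tilde\varphi$.

\subsection{The comparison}

For $f\geq0$ on $D$, let $f^\sharp$ denote its decreasing rearrangement on $[0,V]$. The next lemma is Talenti's argument \cite{Ta}, which was applied to moment spectra in \cite{Mc}. We include the proof because we need the strict inequality.

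\begin{lemma}\label{lemTalenti}
Let $\varphi\in C^\infty(\overline D)$ vanish on $\partial D$, and suppose that $f=-\Delta^P\varphi$ is positive in $D$. Then $\varphi^\sharp\leq\mathcal Gf^\sharp$ on $[0,V)$. If $\Vol(\partial D)>J(V)$, the inequality is strict at every point of $[0,V)$.
\end{lemma}

\begin{proof}
By the maximum principle, $\varphi>0$ in $D$. Let $\mu(t)=\Vol(\{\varphi>t\})$. For a regular value $t\in(0,\max\varphi)$, the Cauchy--Schwarz inequality, the coarea formula and the divergence theorem give
\[
\Vol(\{\varphi=t\})^2\leq-\mu'(t)\int_{\{\varphi>t\}}f\,dV\leq-\mu'(t)\int_0^{\mu(t)}f^\sharp .
\]
Divide by $J(\mu(t))^2$ and integrate over $0<t<\varphi^\sharp(v)$. On this interval $\mu$ is decreasing and larger than $v$. We obtain
\[
\int_0^{\varphi^\sharp(v)}\left(\frac{\Vol(\{\varphi=t\})}{J(\mu(t))}\right)^2dt\ \leq\ (\mathcal Gf^\sharp)(v).
\]
By \eqref{eqIsopJ} and Sard's theorem, the integrand is at least $1$ almost everywhere. By Hopf's lemma $\varphi$ has no critical point on $\partial D$, so the integrand tends to $(\Vol(\partial D)/J(V))^2$ as $t\to0$. Since $\varphi^\sharp(v)>0$ for $v<V$, both assertions follow.
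\end{proof}

The case $\alpha=0$ of the following result contains Theorem \ref{thmB}.

\begin{theorem}\label{thmSpectral}
For all $k\geq1$ we have
\begin{equation}\label{eqSpectral}
\lambda_1(D)\geq\lambda_1(D^*),\qquad\mathcal A_k(D)\leq\mathcal A_k(D^*),\qquad\max_Du_k\leq\tilde u_k(0).
\end{equation}
If $\alpha=0$, equality in any one of these inequalities holds if and only if $D$ is a totally geodesic ball.
\end{theorem}

\begin{proof}
Lemma \ref{lemTalenti} and induction on $k$ give
\[
u_k^\sharp\leq k\,\mathcal Gu_{k-1}^\sharp\leq k\,\mathcal G\tilde u_{k-1}=\tilde u_k .
\]
Integration over $[0,V]$ yields the bound for $\mathcal A_k(D)$. Evaluation at $v=0$ yields the bound for $\max u_k$.

Next let $\varphi$ be a positive first eigenfunction of $D$. The lemma gives $\varphi^\sharp\leq\lambda_1(D)\,\mathcal G\varphi^\sharp$. By the symmetry of $\mathcal G$,
\[
\int_0^V\varphi^\sharp\,\tilde\varphi\,dv\leq\lambda_1(D)\int_0^V\varphi^\sharp\,\mathcal G\tilde\varphi\,dv=\frac{\lambda_1(D)}{\lambda_1(D^*)}\int_0^V\varphi^\sharp\,\tilde\varphi\,dv ,
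\]
which is the eigenvalue bound.

Finally let $\alpha=0$. If $D$ is not a totally geodesic ball, then $\Vol(\partial D)>J(V)$ by Theorem \ref{thmIsop}. Every application of Lemma \ref{lemTalenti} above is then strict, and so is every inequality in \eqref{eqSpectral}. A totally geodesic ball is isometric to $D^*$ and gives equality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
The quotient $I(v)/v$ is decreasing. By \eqref{eqIsopJ}, every smooth compact region $\Omega\subset D$ therefore satisfies
\[
\frac{\Vol(\partial\Omega)}{\Vol(\Omega)}\geq\frac{I(V)}{V}-\alpha=\frac{\Vol(S_R)}{\Vol(B_R)}-\alpha .
\]
The first inequality of the theorem is now Cheeger's inequality \cite[Chapter IV]{Cha}, which bounds $\lambda_1(D)$ from below by one quarter of the square of the infimum of the left side. The second follows from \eqref{eqProfile}.
\end{proof}

\begin{remark}
An extrinsic $R$-ball centered on a minimal submanifold has volume radius at least $R$. For these particular domains the eigenvalue bounds of \cite{CLY,HMP} are therefore stronger than Theorem \ref{thmB}. In exchange, Theorem \ref{thmB} applies to every domain, and its bounds do not depend on how far the domain extends in $\hh^n$.
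\end{remark}

\end{document}
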